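\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Adv}{Adv}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Scalar polynomials capture sum-of-squares\\ for robust planted problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

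\begin{document}
\maketitle

\begin{abstract}
Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer showed that a noise-robust planted problem solved by degree-$d$ sum-of-squares (SoS) is also solved by the top eigenvalue of a large matrix polynomial. They conjectured that one \emph{scalar} polynomial of degree $O(d\log n)$ is enough.

We prove the conjecture, with degree $O(d)$, under the bound on coefficients that their theorem also assumes. The result holds for every product null distribution. It extends to arbitrary semidefinite programs, for which our degree bound is optimal. It also holds when the planted solution tolerates only a small constant rate of noise, with degree $\widetilde O(d\log n)$.

SoS lower bounds thus follow from low-degree likelihood ratio calculations. As examples, we determine the SoS degree trade-off for tensor PCA up to logarithmic factors, and we show that degree $n/\log^4 n$ does not improve on the spectral bound for the Sherrington--Kirkpatrick model.
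\end{abstract}

\tableofcontents

\section{Introduction}

Two kinds of evidence are commonly offered for the hardness of a planted problem. One is a lower bound against the sum-of-squares (SoS) hierarchy. The other is a proof that no low-degree polynomial of the input has a much larger mean under the planted distribution than its standard deviation under the null. The second is usually a short second-moment calculation. The first, since the work of Barak et al.\ on planted clique \cite{BHK}, has usually required a long spectral analysis of a moment matrix, redone for each problem. The two predict the same thresholds in many examples, which raises a question.

\begin{center}
\emph{Does a lower bound for scalar low-degree polynomials imply a lower bound for SoS?}
\end{center}

Hopkins et al.\ \cite{HKP} proved that, for noise-robust problems, SoS is no stronger than the top eigenvalue of a low-degree \emph{matrix} polynomial of dimension $n^{O(d)}$. Ruling out such matrices is itself difficult. They conjectured that scalars suffice \cite[Conjecture 1.2]{HKP}, and we prove this.

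\subsection{SoS and scalar polynomials for robust inference}

Let $\nu$ be a product distribution on instances $I$, and let $\mu$ be any distribution on instances. Consider a system of $n^{O(d)}$ polynomial equations $g_j(x,I)=0$, of degree $O(d)$ in $x\in\R^n$ and constant degree in $I$. As in the formal theorem of \cite{HKP}, all numbers involved, including those in SoS refutations, are at most $n^{O(d)}$.

\begin{theorem}[Informal; see Corollary \ref{cor:conj}]\label{thm:informal}
Suppose that
\begin{itemize}
\item for $I\sim\nu$, the system has a degree-$O(d)$ SoS refutation except with probability $\eta\le 0.1$;
\item for $I\sim\mu$, with probability at least $0.9$ the system has a solution that stays feasible when all but a random $\rho$-fraction of the coordinates of $I$ are re-randomized.
\end{itemize}
Then there is a scalar polynomial $p$ of degree $D$ with
\[
\E_\nu p=0,\qquad \E_\mu p\ge \tfrac12,\qquad \big(\E_\nu p^2\big)^{1/2}\le \rho\sqrt\eta+n^{-d}.
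\]
If $\rho=n^{-0.01}$, then $D=O(d)$. If $\rho<1$ is any constant, then $D=O\big(d\log n\cdot\log^2(d\log n)\big)$.
\end{theorem}

The case $\rho=n^{-0.01}$ is the conjecture, with a degree smaller by a factor of $\log n$. The polynomial is a shift of a nonnegative one that is small on average under $\nu$ and large on the robustly feasible instances. So the matrix in the main theorem of \cite{HKP} can be taken to be $1\times1$.

For constant $d$ and constant $\rho$, the degree is $O(\log n\,(\log\log n)^2)$. This is below the degree $(\log n)^{1+\Omega(1)}$ in Hopkins's low-degree conjecture \cite{Hop}. That conjecture is false for general algorithms \cite{Mao}, but its prediction is therefore correct for SoS refutation of robustly feasible systems, with no symmetry assumption.

The proof uses nothing specific to SoS. For any semidefinite program whose certificates have size $K$, we obtain degree $O(1+\log K/\log(1/\rho))$ once $\rho$ is below a fixed power of $1/\log\log K$. Appendix \ref{app:opt} shows that this is optimal.

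Three things are left open. For constant $\rho$, our upper and lower bounds differ by a factor $(\log\log K)^2$. We do not treat refutations with unbounded coefficients. Finally, we subsample coordinates or vertices independently. This covers the conjecture and the subsampling used in every application in \cite{HKP}, but their spectral theorem allows more general subsampling distributions.

\subsection{Lower bounds for tensor PCA and the Sherrington--Kirkpatrick model}

The constant-noise case gives SoS lower bounds of nearly linear degree.

\begin{theorem}\label{thm:tpca}
Fix $k\ge3$, and let $k/2\le d\le n/\log^4n$. Let $I_e$, for $e\in\binom{[n]}k$, be independent uniform signs. With probability $1-o(1)$ there is a degree-$2d$ pseudoexpectation over $x\in\{\pm n^{-1/2}\}^n$, and hence over the unit sphere, with
\[
\pE\sum_e I_e\prod_{i\in e}x_i\ \ge\ \Omega_k\!\left(\frac{n^{k/4}}{(d\log^3n)^{(k-2)/4}}\right).
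\]
\end{theorem}

This matches the upper bounds of \cite{RRS,BGL} up to logarithmic factors. The earlier lower bounds \cite{HKP,PR} give value $n^{k/4-\eps}$ at degree $n^{c\eps}$ for an unspecified $c>0$.

\begin{theorem}\label{thm:sk}
Let $M$ be an $n\times n$ GOE matrix, scaled so that its limiting spectrum is $[-2,2]$, and let $1\le d\le n/\log^4n$. With probability $1-o(1)$ there is a degree-$2d$ pseudoexpectation over $x\in\{\pm1\}^n$ with $\pE\,x^\top Mx\ge(2-o(1))n$.
\end{theorem}

The true maximum is about $1.53n$. The best earlier bound that we know holds at degree $n^{c}$ for a small constant $c$ \cite{GJJ}.

\subsection{Related work}

\paragraph{On factoring noisy matrix-valued functions.}
Lee, Raghavendra and Steurer \cite{LRS} approximated positive semidefinite (PSD) matrix-valued functions by low-degree squares in order to bound extension complexity. Two recent papers go much further. OpenAI \cite{OAI} factors product averages of such functions to prove an exponential bound for the matching polytope. Kothari and Lin \cite[Lemmas 3.3 and 3.7]{KL} show that a noisy PSD function on the uniform Boolean cube has a factor with small Fourier moments, and deduce nearly exponential bounds for CSPs.

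The latter is the closest work to ours. The scheme of Section \ref{sec:factor} is due to them: take a square root, test it at doubling time scales against thresholds of order $2^jj^2$, and restart on what is rejected. So is the resulting $\log^2$ factor. We carry out this scheme separately for each subsample, on arbitrary product spaces and for vertex subsampling, which requires different estimates. The other new steps are the passage from a refutation to a scalar polynomial and a truncation that avoids hypercontractivity, which sparse models lack. The truncation uses holomorphy of the noise semigroup, an idea that goes back to Pisier \cite{Pis}; see also Mendel and Naor \cite{MN}.

\paragraph{On rigorous consequences of low-degree bounds.}
Low-degree bounds are known to rule out certain symmetric statistics and subgraph counts \cite{HKK}, and eigenvalue tests against the GOE \cite{CL}. They do not rule out all algorithms \cite{HW,BHJK,Mao}. Potechin and Rajendran \cite{PR} give sufficient conditions for pseudocalibration to succeed, but these must be verified for each problem.

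\subsection{Organization}

Section \ref{sec:setup} states the main theorem. Section \ref{sec:factor} proves the factorization behind it, and Section \ref{sec:proof} completes the proof. Section \ref{sec:apps} proves Theorems \ref{thm:tpca} and \ref{thm:sk}.

\paragraph{Notation.}
We write $|\cdot|$ for Euclidean, Frobenius and Hilbert space norms, and $\ip{A,X}=\Tr(AX)$. We write $\|f\|_r=(\E|f|^r)^{1/r}$, where the expectation is over $I\sim\nu$ and any subsampling on which $f$ depends. The standard deviation under $\nu$ is $\sd(f)$. Logarithms are natural. All functions are bounded and measurable.

\section{Semidefinite Certificates and Robust Inference}\label{sec:setup}

\subsubsection*{Sub-instances and degree}

Let $\nu$ be a product probability measure on $\Omega=\prod_{i\in[N]}\Omega_i$. Fix a finite set $V$ of \emph{sites}, and give each coordinate $i$ a nonempty set $v(i)\subseteq V$. A set $W\subseteq V$ \emph{keeps} the coordinates in $S(W)=\{i:v(i)\subseteq W\}$. We write $W\sim\rho$ when each site lies in $W$ independently with probability $\rho$.

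The basic case is $v(i)=\{i\}$. To subsample the vertices of a graph, let $v(i)$ be the two endpoints of the potential edge $i$.

Let $\Pi_Wf$ be the result of integrating out the coordinates outside $S(W)$. We use the Efron--Stein decomposition $f=\sum_{\alpha\subseteq[N]}f_\alpha$, where $f_\alpha$ depends only on the coordinates in $\alpha$ and has mean zero in each of them. Put $v(\alpha)=\bigcup_{i\in\alpha}v(i)$ and $\deg\alpha=|v(\alpha)|$.

A \emph{polynomial of degree at most $D$} is a function with $f_\alpha=0$ whenever $\deg\alpha>D$. Equivalently, it is a sum of functions that each depend only on some $S(U)$ with $|U|\le D$. Degrees are subadditive under products. On Boolean inputs in the basic case this is the usual degree. In general it counts distinct variables or vertices, as in \cite{HKP}.

For $z\in\mathbb C$ let $T_zf=\sum_\alpha z^{\deg\alpha}f_\alpha$. Then $T_\rho f=\E_{W\sim\rho}\Pi_Wf$ for $\rho\in[0,1]$. The \emph{degree-$D$ advantage} $\Adv_D(\mu)$ is the least $a\in[0,\infty]$ such that $\E_\mu p-\E_\nu p\le a\sd(p)$ for all $p$ of degree at most $D$.

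\subsubsection*{Certificates}

A \emph{semidefinite system} consists of symmetric $m\times m$ matrices $C(I)$ and $G_1(I),G_2(I),\dots$, finitely many, whose entries have degree at most $d_0$. It describes the problem of maximizing $\ip{C(I),X}$ subject to $X\succeq0$, $X_{11}=1$ and $\ip{G_j(I),X}=0$ for all $j$. Let $E_{11}$ be the matrix with $\ip{E_{11},X}=X_{11}$.

\begin{definition}
A \emph{certificate} consists of functions $b(I)\ge0$, $A(I)\succeq0$ and $q(I)=(q_j(I))_j$ such that, for every $I$,
\begin{equation}\label{eq:cert}
b(I)E_{11}-C(I)=A(I)+\sum_jq_j(I)G_j(I).
\end{equation}
For $K\ge1$, it is \emph{$K$-bounded} if $b$, $\Tr A$, $|q|$ and $(\sum_j|G_j|^2)^{1/2}$ are at most $K$ everywhere.
\end{definition}

A certificate proves that the optimum is at most $b(I)$. Its dependence on $I$ is arbitrary.

\subsubsection*{Robust solutions}

\begin{definition}
Fix $K\geq1$ and $\zeta\ge0$. A matrix $X\succeq0$ with $X_{11}=1$ and $|X|\le K$ is a \emph{robust solution} for $(W,I)$ if
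\[
\Pi_W\Big[\sum_j\ip{G_j,X}^2\Big](I)\le\zeta^2 .
\]
Let $\val_W(I)$ be the supremum of $0$ and of the values $\ip{\Pi_WC(I),X}$ of robust solutions.
\end{definition}

\subsubsection*{Main theorem}

From now on fix $\delta\in(0,1/2]$ and assume $0<\rho\le1-\delta$. Implied constants may depend on $\delta$. For $L\ge3$ put
\[
L'=\begin{cases}L&\text{if }\rho\le(\log L)^{-4},\\ L\log^2L&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $(b,A,q)$ be a $K$-bounded certificate with $|q|\le\kappa$ everywhere, where $0<\kappa\le K$. Let $\eps\in(0,1]$, $\eps'=\eps+2\zeta\kappa$ and $L=d_0+2\log(16K^3/\eps)$. There is a polynomial $p\ge0$ of degree at most
\[
D=O\Big(1+d_0+\frac{L'}{\log(1/\rho)}\Big)
\]
such that
\[
p(I)\ge\E_{W\sim\rho}\val_W(I)\quad\text{for every }I,\qquad\text{and}\qquad \|p-T_\rho b\|_2\le\eps'.
\]
Consequently, for every distribution $\mu$,
\begin{equation}\label{eq:main}
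\E_{I\sim\mu}\ \E_{W\sim\rho}\val_W(I)\ \le\ \E_\nu b+\eps'+\big(\rho\sd(b)+\eps'\big)\Adv_D(\mu).
\end{equation}
\end{theorem}

We now specialize to SoS refutations. Consider equations $g_j(x,I)=0$ of degree at most $2d$ in $x\in\R^n$ and at most $d_0$ in $I$. Let $B\ge\max(d,d_0,1)$ with $B\le n^{O(1)}$. Assume that $n^B$ bounds the number of equations and, for every $I$, their coefficients as polynomials in $x$. (Gaussian entries can be clipped inside the equations; this does not change degrees.) Let $x^{\le d}$ be the vector of monomials of degree at most $d$.

Call $I$ \emph{refuted} if the system has a degree-$2d$ SoS refutation whose numbers are at most $n^B$. Call $(W,I)$ \emph{good} if some $x$ with $|x^{\le d}|\le n^B$ satisfies all the equations with probability at least $1-n^{-C_0B}$ when the coordinates outside $S(W)$ are resampled from $\nu$. Here $C_0$ is a large absolute constant.

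\begin{corollary}\label{cor:conj}
Let $\eta$ be the probability that $I\sim\nu$ is not refuted. There is a polynomial $p$ with
\[
p(I)\ge\Pr_{W\sim\rho}[(W,I)\text{ is good}]\quad\text{for every }I,\qquad \E_\nu p\le\eta+n^{-B},\qquad\sd(p)\le\rho\sqrt\eta+n^{-B}.
\]
Its degree is $O(B)$ if $\rho=n^{-0.01}$, and $O(B\log n\cdot\log^2(B\log n))$ if $\rho<1$ is a constant.
\end{corollary}

Taking $B=O(d)$ and subtracting $\E_\nu p$ gives Theorem \ref{thm:informal}.

\begin{remark}
In \cite[Theorem 2.6]{HKP}, robust inference is assumed to fail with total probability at most $n^{-8B}$. By Markov's inequality, the same assumption with $2C_0$ in place of $8$ makes $(W,I)$ good with probability $1-n^{-C_0B}$. On the uniform cube in the basic case, a nonzero polynomial of degree $d_0$ is nonzero with probability at least $2^{-d_0}$. There, any failure probability below $2^{-d_0}$ can replace $n^{-C_0B}$ in the definition of a good pair.
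\end{remark}

\section{Factoring Subsampled PSD Matrices}\label{sec:factor}

We show that, after subsampling, a PSD matrix-valued function is nearly the Gram matrix of a function with exponentially decaying high-degree part. For a real Hilbert space $H$ and $F\in H^m$, write $FF^\top$ for the $m\times m$ Gram matrix, so that $|F|^2=\Tr FF^\top$. Put
\[
R=\rho^{-\delta/80}.
\]

\begin{theorem}\label{thm:factor}
Let $L\ge3$. There is a finitely supported random variable $\omega$, which determines a set $W\sim\rho$, with the following property. Let $A$ be a PSD matrix-valued function with $\Tr A\le1$. Then for each $\omega$ there are a Hilbert space $H$ and a function $F:\Omega\to H^m$, depending only on the coordinates in $S(W)$, such that
\begin{enumerate}
\item[(a)] $FF^\top\preceq\Pi_WA$ everywhere;
\item[(b)] $\|\Pi_WA-FF^\top\|_2\le4e^{-L}$;
\item[(c)] $\|T_RF\|_2\le e^{O(L')}$.
\end{enumerate}
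\end{theorem}

The idea is to erase sites gradually. A component of $A^{1/2}$ that loses few sites probably has low degree, so we keep it. The remaining components form a smaller PSD matrix, on which we start again.

For a family $\cE$ of subsets of $[N]$ and a matrix-valued $Z$, write $Z_\cE=\sum_{\alpha\in\cE}Z_\alpha$. If $\alpha\setminus S(W)\ne\beta\setminus S(W)$, then $\Pi_W[Z_\alpha Z_\beta^*]=0$, as one sees by integrating over a coordinate where they differ. Hence, if $\cE_1,\cE_2,\dots$ partition the sets $\alpha$ according to a rule that depends only on $\alpha\setminus S(W)$, then
\begin{equation}\label{eq:orth}
\Pi_W[ZZ^*]=\sum_j\Pi_W[Z_{\cE_j}Z_{\cE_j}^*].
\end{equation}

\paragraph{The erasure process.}
Let $r=\lceil4L\rceil$, and let $J$ be least with $2^J\ge r$. Start from $W_0=V$. For $5r$ steps, obtain $W_{u+1}$ from $W_u$ by keeping each site with probability $(1-\delta)^{1/(5r)}$. Obtain $W$ from $W_{5r}$ by keeping each site with probability $\rho/(1-\delta)$. Then $W\sim\rho$. Let $\omega$ be the whole sequence.

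\paragraph{Attempts.}
We define PSD functions $A_u$, where $A_u$ depends only on $W_0,\dots,W_u$ and the coordinates in $S(W_u)$. Set $A_0=A$. At each time $u<r$ we start an \emph{attempt} on $Y=A_u^{1/2}$.

The attempt has stages $j=0,\dots,J$. Stage $j$ lasts $2^j$ steps and ends at time $u+s_j$, where $s_j=2^{j+1}-1$. All stages end before time $5r$. If stage $j$ runs from time $a$ to time $a'$, put
\[
N_j(\alpha)=\big|v(\alpha\cap S(W_a))\setminus W_{a'}\big|\qquad(\alpha\subseteq S(W_u)).
\]
Say that $\alpha$ \emph{passes} stage $j$ if $N_j(\alpha)\le t_j$, where $t_j=100\cdot2^jj^2$. Let $\cE_j$ consist of the sets that first fail at stage $j$, and let $\cE_*$ consist of those that pass every stage.

A site counted by $N_j(\alpha)$ belongs to a coordinate outside $S(W_{a'})$. So, given $\omega$, membership in $\cE_j$ depends only on $\alpha\setminus S(W_{u+s_j})$. The \emph{piece rejected at stage $j$} is
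\[
Q_{u,j}=\Pi_{W_{u+s_j}}\big[Y_{\cE_j}Y_{\cE_j}^\top\big].
\]
For $u\ge1$, let $A_u$ be the sum of all pieces rejected at time $u$, that is, of the $Q_{u',j}$ with $u'<r$ and $u'+s_j=u$. By \eqref{eq:orth}, for $u<r$,
\begin{equation}\label{eq:split}
\Pi_WA_u=\Pi_W\big[Y_{\cE_*}Y_{\cE_*}^\top\big]+\sum_{j=0}^J\Pi_WQ_{u,j}.
\end{equation}

The next two lemmas show that the rejected pieces are small.

\begin{lemma}\label{lem:early}
$\|Q_{u,0}\|_2\le\|A_u\|_2/\sqrt2$.
\end{lemma}

\begin{proof}
Let $\Pi=\Pi_{W_{u+1}}$. Since $t_0=0$, we have $Y_{\cE_0}=Y-\Pi Y$. Let $Y'$ be a copy of $Y$ with the coordinates outside $S(W_{u+1})$ resampled. Then $Q_{u,0}$ is the conditional expectation of $\frac12(Y-Y')^2$ given the kept coordinates.

We have $-Y'\preceq Y-Y'\preceq Y$. By Weyl's monotonicity theorem, applied separately to the positive and the negative eigenvalues, $\Tr(Y-Y')^4\le\Tr Y^4+\Tr Y'^4$. Jensen's inequality now gives $\|Q_{u,0}\|_2^2\le\frac14\E\Tr(Y-Y')^4\le\frac12\|A_u\|_2^2$.
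\end{proof}

\begin{lemma}\label{lem:late}
For $1\le j\le J$, $\|Q_{u,j}\|_2\le e^{-5\cdot2^j}\|A_u\|_2$.
\end{lemma}

\begin{proof}
Condition throughout on $W_0,\dots,W_u$. We first show that, for every $\alpha$,
\begin{equation}\label{eq:late}
\Pr[\alpha\in\cE_j]\le e^{-10\cdot2^j}.
\end{equation}
Condition further on the process up to the time $a$ when stage $j-1$ begins, and let $U=v(\alpha\cap S(W_a))$. Each site of $U$ is independently erased during stage $j-1$ with some probability $\lambda$. It is erased during stage $j$ with probability $\lambda'=(1-\lambda)(1-(1-\lambda)^2)\le2\lambda$. The number of sites of the first kind is $N_{j-1}(\alpha)$, and the number of the second kind is at least $N_j(\alpha)$.

Let $\gamma=1/(10j)$ and $\gamma'=2\gamma(1+4\gamma)$. With $x=2\gamma+2\gamma^2\le0.22$, we have $2(e^\gamma-1)\le x$ and $\gamma'\ge x+x^2$. Hence $1-e^{-\gamma'}\ge x\ge2(e^\gamma-1)$. Markov's inequality gives
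\begin{align*}
\Pr[N_{j-1}\le t_{j-1},\ N_j>t_j]
&\le e^{\gamma't_{j-1}-\gamma t_j}\big(1-\lambda(1-e^{-\gamma'})+\lambda'(e^\gamma-1)\big)^{|U|}\\
&\le\exp\Big(100\cdot2^j\gamma\,\big[(1+4\gamma)(j-1)^2-j^2\big]\Big).
\end{align*}
The bracket is at most $-j$, which proves \eqref{eq:late}.

Now write $Q=Q_{u,j}$, $\cE=\cE_j$ and $\Pi=\Pi_{W_{u+s_j}}$. On the strip $0\le\operatorname{Re}z\le1$ define
\[
\varphi(z)=Q^z\,(A_u^{1-z})_\cE ,
\]
where all powers of a PSD matrix vanish on its kernel. As a map into $L^2$, $\varphi$ is bounded and continuous on the strip, and holomorphic inside it.

If $\operatorname{Re}z=0$, then $Q^z$ is a contraction and $|A_u^{1-z}|=|A_u|$. Parseval's identity and \eqref{eq:late} give $\|\varphi(z)\|_2\le e^{-5\cdot2^j}\|A_u\|_2$.

If $\operatorname{Re}z=1$, then $Z=A_u^{1-z}$ is a contraction. By \eqref{eq:orth}, $\Pi[Z_\cE Z_\cE^*]\preceq\Pi[ZZ^*]\preceq\Id$. Since $Q$ depends only on the coordinates kept by $\Pi$,
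\[
\|\varphi(z)\|_2^2=\E\Tr\big(Q^2\,\Pi[Z_\cE Z_\cE^*]\big)\le\|Q\|_2^2 .
\]

Finally, $\|\varphi(1/2)\|_2^2=\E\Tr(Q\,\Pi[Y_\cE Y_\cE^\top])=\|Q\|_2^2$. The three-lines theorem gives $\|Q\|_2^2\le e^{-5\cdot2^j}\|A_u\|_2\|Q\|_2$. Divide by $\|Q\|_2$, square, and average over $W_0,\dots,W_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Let $F$ be the horizontal concatenation of the matrices $Y_{\cE_*}$ from the $r$ attempts. We regard it as a function of the coordinates in $S(W)$ whose entries lie in $L^2$ of the other coordinates. Thus $FF^\top$ is the sum over attempts of $\Pi_W[Y_{\cE_*}Y_{\cE_*}^\top]$. Summing \eqref{eq:split} over $u<r$ and cancelling gives
\[
\Pi_WA=FF^\top+\sum_{u\ge r}\Pi_WA_u .
\]
This proves (a). Summing \eqref{eq:split} only over the attempts before time $u$ shows in the same way that $\Pi_WA_u\preceq\Pi_WA$. So $\E\Tr A_u\le1$.

For (b), we have $\|A_0\|_2\le1$ and
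\[
\frac1{\sqrt2}\cdot\frac43+\sum_{j\ge1}e^{-5\cdot2^j}\Big(\frac43\Big)^{s_j}<1 .
\]
By induction and Lemmas \ref{lem:early} and \ref{lem:late}, $\|A_u\|_2\le(3/4)^u$. The remainder therefore has norm at most $4(3/4)^r\le4e^{-L}$.

For (c), Parseval's identity shows that attempt $u$ contributes to $\|T_RF\|_2^2$ the amount
\begin{equation}\label{eq:weighted}
\E\sum_\alpha|Y_\alpha|^2\,\mathbf 1[\alpha\in\cE_*]\,R^{2\deg(\alpha\cap S(W))}.
\end{equation}
Condition on the process up to the time $a$ when its last stage begins, and let $U=v(\alpha\cap S(W_a))$. Each site of $U$ is erased during that stage with probability $\lambda\ge1-(1-\delta)^{1/5}\ge\delta/5$. It survives into $W$ with probability $\pi\le\rho/(1-\delta)\le2\rho$. These two events are disjoint.

For $y>1$ we have $\mathbf 1[\alpha\in\cE_*]\le y^{t_J-N_J(\alpha)}$. Also $\deg(\alpha\cap S(W))\le|U\cap W|$. So the conditional expectation of the last two factors in \eqref{eq:weighted} is at most
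\[
y^{t_J}\big(1-\lambda(1-1/y)+\pi(R^2-1)\big)^{|U|}.
\]
This is at most $y^{t_J}$ provided that $R^2-1\le\delta(1-1/y)/(10\rho)$.

Take $y=1+1/\log^2L$ if $\rho\le(\log L)^{-4}$, and $y=2$ otherwise. In both cases $1-1/y\ge\sqrt\rho/2$. The proviso then holds, because $R^2=(\rho^{-1/2})^{\delta/20}\le1+\delta/(20\sqrt\rho)$. Since $t_J=O(L\log^2L)$, we have $y^{t_J}=e^{O(L')}$ in both cases. Hence $\|T_RF\|_2^2\le y^{t_J}\sum_{u<r}\E\Tr A_u\le e^{O(L')}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We will replace each term of the averaged certificate by a polynomial that has the right sign on robust solutions. The error in the resulting identity is then a polynomial too, and its square enters the distinguisher. To control the variance of that square we need approximations in $L^8$.

\paragraph{Truncation.}
Write $f^{=i}=\sum_{\deg\alpha=i}f_\alpha$.

\begin{lemma}\label{lem:trunc}
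Let $f$ be a function with values in a real Hilbert space, where both may depend on $\omega$. Suppose $|f|\le1$ everywhere and $\|T_Rf\|_2\le M$, with $M\ge1$. For each $\ell\geq 0$ there is a real linear combination $\tilde f$ of $f^{=0},\dots,f^{=\ell}$ with
\[
\|f-\tilde f\|_8\le O(M)\,\rho^{c\ell},
\]
where $c>0$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Let $\Phi$ map the complement of $[0,1]$ conformally onto $\{|w|>1\}$, with $2z-1=(\Phi+1/\Phi)/2$. Extend $|\Phi|$ by $1$ on $[0,1]$. Then $|2z-1|\le|\Phi(z)|\le4|z|+3$, so $|\Phi(z)|\ge R$ when $|z|\ge R$. The set $\mathcal U=\{|\Phi|<R^{1/4}\}$ is thus an open ellipse that contains $[0,1]$ and lies in the disc $\{|z|<R\}$.

We claim that $\|T_zf\|_8\le2M$ on $\mathcal U$. For $z\in[0,1]$, the operator $T_z$ is an average, so $|T_zf|\le1$ everywhere. For other $z\in\mathcal U$, consider harmonic measure from $z$ in the disc slit along $[0,1]$, and let $h_z$ be its restriction to the circle $|\xi|=R$. By the maximum principle, $h_z$ has mass at most $\log|\Phi(z)|/\log R\le1/4$.

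For fixed $(\omega,I)$, the function $z\mapsto\log|T_zf|$ is subharmonic, and it is nonpositive on the slit. Using this and then Jensen's inequality,
\[
|T_zf|^8\le\exp\Big(\int2\log^+|T_\xi f|\cdot4\,dh_z(\xi)\Big)\le1+4\int|T_\xi f|^2\,dh_z(\xi).
\]
On the circle, $\|T_\xi f\|_2=\|T_Rf\|_2$. Taking expectations gives $\|T_zf\|_8^8\le1+M^2$, which proves the claim.

Let $\psi$ map the unit disc conformally onto $\mathcal U$ with $\psi(0)=0$, and let $w_0=\psi^{-1}(1)$. Expand $T_{\psi(w)}f=\sum_jg_jw^j$. Since $\psi(0)=0$, each $g_j$ is a linear combination of $f^{=0},\dots,f^{=j}$. Cauchy's formula gives $\|g_j\|_8\le2M$. As $f=\sum_jg_jw_0^j$, the real part $\tilde f$ of $\sum_{j\le\ell}g_jw_0^j$ satisfies
\[
\|f-\tilde f\|_8\le2M|w_0|^{\ell+1}/(1-|w_0|).
\]
By the Schwarz lemma, $|w_0|<1$ is nonincreasing in $R$. For large $R$ it is at most $4/(R^{1/4}-3)$, because $\mathcal U$ contains the disc of radius $(R^{1/4}-3)/4$ about $0$. Since $R\ge(1-\delta)^{-\delta/80}>1$, it follows that $|w_0|\le\rho^c$ for some $c=c(\delta)>0$.
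\end{proof}

\paragraph{Equality constraints.}
Only part of the multiplier vector $q$ matters after averaging. Let
\[
q^W=\sum_{\alpha:\ |v(\alpha)\setminus W|\le d_0}q_\alpha .
\]
As with $F$, regard $q^W$ as a function of the coordinates in $S(W)$ with values in $L^2$ of the others. Norms and $T_R$ refer to this view.

\begin{lemma}\label{lem:mult}
We have $\Pi_W[q_jG_j]=\Pi_W[q^W_jG_j]$ for every $j$. Moreover $|q^W|\le\kappa$ everywhere, and $\|T_Rq^W\|_2^2\le2^{d_0}\kappa^2$ for $W\sim\rho$.
\end{lemma}

\begin{proof}
The set $v(\alpha)\setminus W$ depends only on $\alpha\setminus S(W)$. A component $(q_j)_\alpha$ contributes to $\Pi_W[q_jG_j]$ only if $\alpha\setminus S(W)=\beta\setminus S(W)$ for some $\beta$ with $\deg\beta\le d_0$. In that case $|v(\alpha)\setminus W|\le d_0$, which proves the first claim. The second follows from \eqref{eq:orth}. For the third, for every $\alpha$,
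\[
\E_W\Big[\mathbf 1\big[|v(\alpha)\setminus W|\le d_0\big]R^{2\deg(\alpha\cap S(W))}\Big]\le2^{d_0}\Big(\rho R^2+\frac{1-\rho}2\Big)^{\deg\alpha}\le2^{d_0},
\]
because $\rho R^2\le\sqrt\rho\le(1+\rho)/2$. Now apply Parseval's identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:factor} to $A/K$ and to the $1\times1$ matrix $b/K$, with the same $\omega$. Multiplying the factors by $\sqrt K$ gives functions $F$ and $f$ with $|F|,|f|\le\sqrt K$.

Apply Lemma \ref{lem:trunc} to $F/\sqrt K$, $f/\sqrt K$ and $q^W/\kappa$, with $M=e^{O(L')}$. For some $\ell=O(1+L'/\log(1/\rho))$ we obtain $\tilde F$, $\tilde f$ and $\tilde q$, of degree at most $\ell$ in the kept coordinates, with
\[
\|F-\tilde F\|_8,\ \|f-\tilde f\|_8\le\sqrt Ke^{-L},\qquad\|q^W-\tilde q\|_8\le\kappa e^{-L}.
\]
Define
\[
\tilde A=\tilde F\tilde F^\top,\qquad\tilde b=|\tilde f|^2,\qquad\tilde G=\sum_j\Pi_W[\tilde q_jG_j],\qquad Z=\tilde bE_{11}-\Pi_WC-\tilde A-\tilde G .
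\]
These are polynomials of degree at most $2\ell+d_0$. Moreover $\tilde A\succeq0$ and $\tilde b\ge0$ at \emph{every} instance.

\emph{The residual $Z$ is small.} Apply $\Pi_W$ to \eqref{eq:cert} and use Lemma \ref{lem:mult}. This gives
\[
Z=(\tilde b-\Pi_Wb)E_{11}-(\tilde A-\Pi_WA)-\sum_j\Pi_W\big[(\tilde q_j-q^W_j)G_j\big].
\]
Since $|\tilde A-FF^\top|\le2|F||F-\tilde F|+|F-\tilde F|^2$, we have $\|\tilde A-FF^\top\|_4\le3Ke^{-L}$. The matrix $\Pi_WA-FF^\top$ has norm at most $K$ everywhere and at most $4Ke^{-L}$ in $L^2$. So it has norm at most $2Ke^{-L/2}$ in $L^4$. The same bounds apply to $b$. Therefore
\[
\|\tilde A-\Pi_WA\|_4,\ \|\tilde b-\Pi_Wb\|_4\le5Ke^{-L/2}.
\]
By Cauchy--Schwarz, the last term of $Z$ has norm at most $K|\tilde q-q^W|$ everywhere. Hence $\|Z\|_4\le\sigma$, where $\sigma=11K^2e^{-L/2}$.

\emph{The polynomial.} Let $X$ be a robust solution for $(W,I)$. Then $\ip{\tilde A,X}\ge0$, and $|\ip{\tilde G,X}|\le\zeta|\tilde q|$ by Cauchy--Schwarz. So, at $I$,
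\[
\ip{\Pi_WC,X}\le\tilde b+\zeta|\tilde q|+K|Z|\le p_\omega,\qquad\text{where}\quad p_\omega=\tilde b+\frac\zeta2\Big(\kappa+\frac{|\tilde q|^2}\kappa\Big)+\frac K2\Big(\sigma+\frac{|Z|^2}\sigma\Big).
\]
The polynomial $p_\omega$ is nonnegative, has degree at most $4\ell+2d_0$, and does not depend on $X$. Thus $p_\omega\ge\val_W$ everywhere. Since $\|\tilde q\|_4\le(1+e^{-L})\kappa$,
\[
\|p_\omega-\Pi_Wb\|_2\le5Ke^{-L/2}+2\zeta\kappa+K\sigma\le16K^3e^{-L/2}+2\zeta\kappa\le\eps'.
\]
So $p=\E_\omega p_\omega$ has both required properties. Finally, $\E_\nu p\le\E_\nu b+\eps'$ and $\sd(p)\le\sd(T_\rho b)+\eps'\le\rho\sd(b)+\eps'$. These give \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
Index matrices by the monomials of degree at most $d$, with the constant monomial first, and put $X(x)=x^{\le d}(x^{\le d})^\top$. We use two kinds of constraint matrices. The first kind represent the products of an equation $g_j$ with a monomial, of total degree at most $2d$. The second kind form an orthonormal basis of the symmetric matrices orthogonal to every $X(x)$. Let $C=E_{11}$.

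On a refuted instance, the refutation gives \eqref{eq:cert} with $b=0$. The multipliers of the second kind are at most the norm of the sum of the other terms. On any other instance, take $b=1$, $A=0$ and $q=0$. This certificate is $K$-bounded for some $K=n^{O(B)}$ with $K\ge n^{2B}$. It has $\E_\nu b=\eta$ and $\sd(b)\le\sqrt\eta$.

If $x$ shows that $(W,I)$ is good, then $X(x)$ is a robust solution of value $1$, with $\zeta=K^2n^{-C_0B/2}$. Take $\kappa=K$ and $\eps=n^{-B}/2$. For large $C_0$ we have $\eps'\le n^{-B}$. Also $L=O(B\log n)$, so $L'=L$ when $\rho=n^{-0.01}$ and $n$ is large. Theorem \ref{thm:main} gives the result.
\end{proof}

\subsection{Inequality constraints}

An inequality that does not involve $I$ adds a diagonal block to $X$. A bound on an objective function is covered by the matrix $C$. A refutation may also contain a term $a(x)h(x,I)$, where $h\ge0$ is a constraint that depends on $I$ and $a$ is a sum of squares. We can handle such a term when $h$ is concentrated at the planted solution.

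Suppose that $h$ has constant degree in $x$ and in $I$. Let $\theta>0$, and suppose that $\theta^{\pm1}$, the coefficients of $h$ and the entries of the planted solution are at most $n^{O(1)}$. Put $\Delta=h/\theta-1$. For an integer $r\geq1$, suppose that $\Pi_W[\Delta^{4r}]\le\tau^{4r}$ at the planted solution, where $\tau\le1/2$.

Let $s=\sqrt\theta\sum_{i\le r}\binom{1/2}i\Delta^i$ and $g=h-s^2$. Since $\sum_i|\binom{1/2}i|=2$, we have $|g|\le4\theta\max(|\Delta|^{r+1},\Delta^{2r})$. Hence $(\Pi_Wg^2)^{1/2}\le8\theta\tau^{r+1}$.

The identity $ah=as^2+ag$ turns the refutation into one that uses the equation $g=0$ in place of $h\ge0$. Now $K=n^{O(B+r)}$ and the degree in $I$ is $O(B+r)$. The multiplier of $g$ is still $a$. Constraints of the second kind hold exactly, so we may scale them up until their multipliers have norm at most $1$. Thus $\kappa=n^{O(B)}$ as before, and $r=O(1+B\log n/\log(1/\tau))$ is enough to keep $\zeta\kappa$ below $n^{-B}/4$.

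For $\rho=n^{-0.01}$, Theorem \ref{thm:main} then gives degree $O(B)$ if $\tau=n^{-\Omega(1)}$, and degree $O(B\log n)$ if $\tau=1/2$.

\section{Applications to Random Optimization Problems}\label{sec:apps}

Here $v(i)=\{i\}$. Let $f(x,I)$ be multilinear of degree at most $2d$ in $x\in\{\pm1\}^n$, where $d\le n$. Suppose that its coefficients have degree at most $1$ in $I$, that they are at most $n^{O(1)}$, and that its constant term $f_\emptyset$ is nonnegative. Let $b(I)$ be the maximum of $\pE f(x,I)$ over degree-$2d$ pseudoexpectations on the hypercube.

\begin{lemma}\label{lem:cube}
Let $\rho<1$ be a constant. There is $D=O(d\log^3n)$ such that, for every joint law of $(x,I)$ with $I\sim\mu$,
\[
\E_{(x,I)}\big[T_\rho f(x,\cdot)(I)\big]\le\E_\nu b+1+(\sd(b)+1)\Adv_D(\mu).
\]
\end{lemma}

\begin{proof}
Index $X$ by the subsets of $[n]$ of size at most $d$. Let the $G_j$ be an orthonormal basis for the constraints saying that $X_{S,T}$ depends only on $S\triangle T$, and let $C$ represent $f$. The identity matrix is strictly feasible. So $b\ge f_\emptyset\ge0$, and strong duality gives \eqref{eq:cert}.

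Pairing \eqref{eq:cert} with $\Id$ gives $\Tr A=b-f_\emptyset$. Hence the certificate is $n^{O(d)}$-bounded. The moment matrix of any $x\in\{\pm1\}^n$ is a robust solution with $\zeta=0$. Apply \eqref{eq:main} with $\eps=1$.
\end{proof}

\subsection{Tensor PCA}

The advantage calculation below is standard; compare \cite{HKP,KWB}.

\begin{proof}[Proof of Theorem \ref{thm:tpca}]
Let $N=\binom nk$ and $f=\sum_eI_ex^e$, where $x^e=\prod_{i\in e}x_i$. Take $\rho=1/2$ and $D$ from Lemma \ref{lem:cube}. For large $n$ we have $D\le n$. In the planted model, $x\in\{\pm1\}^n$ is uniform, and the $I_e$ are independent signs with means $\beta x^e$, where
\[
\beta^{-2}=2e\,(kn)^{k/2}D^{k/2-1}.
\]
The character of a set of $j$ hyperedges has planted mean $\beta^j$ if all vertex degrees are even, and $0$ otherwise. By pairing up the $kj$ vertex slots, there are at most $(kjn)^{kj/2}/j!$ such sets. Hence
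\[
\Adv_D(\mu)^2\le\sum_{j=1}^D\big(e\beta^2(kn)^{k/2}j^{k/2-1}\big)^j\le1 .
\]
Changing one entry of $I$ changes $b$ by at most $2$, so $\sd(b)\le\sqrt N$ by the Efron--Stein inequality. Lemma \ref{lem:cube} gives $\E b\ge\beta N/2-\sqrt N-2$. Since $D\le n$, we have $\beta\sqrt N=\Omega_k(\sqrt n)$. By Chebyshev's inequality, $b\ge\beta N/4$ with probability $1-o(1)$. Rescaling $x$ by $n^{-1/2}$ gives value $\Omega_k(n^{k/4}D^{-(k-2)/4})$.
\end{proof}

\subsection{The Sherrington--Kirkpatrick model}

We use the planted model of Bandeira, Kunisky and Wein \cite{BKW}, and the reduction to a Boolean vector near a random subspace from \cite{BKW,MRX}.

\begin{proof}[Proof of Theorem \ref{thm:sk}]
Fix a small $\gamma>0$, and put $N=\lfloor(1-\gamma)n\rfloor$ and $\eta=\gamma^3/27$. The instance is an $N\times n$ standard Gaussian matrix $G$. Its coordinates are its rows $g_i$. Let $\bar g_i=g_i\mathbf 1[|g_i|^2\le2n]$, and put
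\[
f=2n^3-\sum_i\ip{\bar g_i,x}^2,\qquad w=2n^3-b=\min_{\pE}\ \pE\sum_i\ip{\bar g_i,x}^2 .
\]
Replacing one row by an independent copy $g'$ increases $w$ by at most $g'^\top\Sigma g'$, where $\Sigma=\pE xx^\top$ comes from a minimizer for $G$. Since $\Sigma\succeq0$ and $\Tr\Sigma=n$, this increase has second moment at most $3n^2$. The Efron--Stein inequality gives $\sd(w)^2\le3n^3$.

In the planted model, $x$ is uniform and the rows are independent with law $\mathcal N(0,\Id-(1-\eta)xx^\top/n)$. Take $\rho=1-\eta$, so that $D=O(d\log^3n)=o(n)$. Let $x,x'$ be independent, and let $s=\ip{x,x'}/n$. The two one-row likelihood ratios have inner product $\Gamma=(1-(1-\eta)^2s^2)^{-1/2}$. Hence
\[
1+\Adv_D(\mu)^2=\E_{x,x'}\sum_{j\le D}\binom Nj(\Gamma-1)^j .
\]
When $s^2\le\gamma/2$, the sum is at most $\Gamma^N\le\exp((1-\gamma/2)ns^2/2)$. This has expectation at most $(\gamma/2)^{-1/2}$, because $\sqrt n\,s$ is $1$-subgaussian. The event $s^2>\gamma/2$ has probability at most $2e^{-\gamma n/4}$. On it the sum is $e^{o(n)}$, because $\Gamma=O_\gamma(1)$ and $D=o(n)$. So $\Adv_D(\mu)=O_\gamma(1)$.

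A kept row has $\E\ip{g_i,x}^2=\eta n$, and a resampled row has $\E\ip{g_i,x}^2=n$. The left side of Lemma \ref{lem:cube} is therefore at least $2n^3-2\eta n^2$. So $\E w\le2\eta n^2+O_\gamma(n^{3/2})$, and $w\le3\eta n^2$ with probability $1-o(1)$.

With probability $1-o(1)$, no row is clipped and the least singular value of $G$ is at least $\sqrt n-\sqrt N-o(\sqrt n)\ge\gamma\sqrt n/3$. Let $P$ be the projection onto the row space of $G$. A minimizing pseudoexpectation then has $\pE|Px|^2\le27\eta n/\gamma^2=\gamma n$.

The kernel of $G$ is a uniformly random subspace of dimension $\lceil\gamma n\rceil$. So we can couple $G$ with $M$ in such a way that this kernel is the span of the top $\lceil\gamma n\rceil$ eigenvectors of $M$. Let $\lambda$ be the smallest of their eigenvalues; it is positive with probability $1-o(1)$. Then
\[
\pE\,x^\top Mx\ge\lambda(1-\gamma)n-\|M\|_{\mathrm{op}}\,\gamma n .
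\]
We have $\|M\|_{\mathrm{op}}\to2$ in probability. By the semicircle law, $\lambda$ converges to a limit that tends to $2$ as $\gamma\to0$. Since $\gamma$ was arbitrary, the theorem follows.
\end{proof}

\appendix

\section{A lower bound on the degree}\label{app:opt}

The next example shows that Theorem \ref{thm:main} needs degree $\Omega(\log(K/\eps)/\log(2/\rho))$.

\begin{proposition}
For every $\rho\in(0,1)$ and integer $D\ge1$, there are a semidefinite system on the uniform cube with $d_0=1$, a $K$-bounded certificate with $K=(2/\rho)^{O(D)}$, and a distribution $\mu$, for which \eqref{eq:main} fails at degree $D$ with $\eps=\rho/4$ and $\zeta=0$.
\end{proposition}

\begin{proof}
Let $N=\lceil C_1D/\rho^3\rceil$, where $C_1$ is a large constant. By the Gilbert--Varshamov argument, there is a binary matrix with $N$ columns, any $D$ of which are linearly independent, whose row space has size at most $2(eN/D)^D$. Write this row space as $\mathcal C\subseteq\{\pm1\}^N$, and let $\mu$ be uniform on it. Then $\mu$ is $D$-wise independent, so $\Adv_D(\mu)=0$.

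Use diagonal matrices indexed by $\{1\}\sqcup\mathcal C$. Take the single constraint $G_1=E_{11}-\sum_{c\in\mathcal C}E_{cc}$, and the objective $C(I)=\sum_c\ip{c,I}E_{cc}/N$. Let $b(I)=\max_c\ip{c,I}/N$. This is nonnegative, because the codewords average to zero. Then \eqref{eq:cert} holds with $q_1=b$ and $A=\sum_c(b-\ip{c,I}/N)E_{cc}$. So we may take $K=O(|\mathcal C|)$.

The subgaussian maximal inequality gives $\E_\nu b\le\sqrt{2\log|\mathcal C|/N}$, which is at most $\rho/4$ when $C_1$ is large. If $I=c\in\mathcal C$, then $X=E_{11}+E_{cc}$ is a robust solution of value $|W|/N$. So the left side of \eqref{eq:main} is at least $\rho$, while the right side is at most $\rho/2$.
\end{proof}

\end{document}
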